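# Hierarchical hyperbolicity of cubulated groups: an exact criterion and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group act properly and cocompactly on a CAT(0) cube complex. We show that the complex has a hierarchically hyperbolic structure inducing the cubical median if and only if the hyperplane stabilisers satisfy one chain condition, and that the group is then hierarchically hyperbolic. This removes the essential index condition from the Hagen–Susse criterion for hierarchical hyperbolicity. We then show that a cocompactly cubulated group of Shepherd is not quasi-isometric to any hierarchically hyperbolic space. Finally, we construct a cocompact CAT(0) square complex containing a convex staircase.

## 1. Introduction

Throughout, $G$ acts properly and cocompactly on a locally finite CAT(0) cube complex $X$. We write HHS and HHG for hierarchically hyperbolic space and group.

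### Previous results

Behrstock, Hagen and Sisto [BHS1] proved that if $X$ has a factor system, then $X$ is an HHS and $G$ is an HHG. They asked whether every cocompactly cubulated group is an HHG [BHS2, Question A].

Hagen and Susse [HS, Theorem A] obtained a factor system under any one of three hypotheses:

- the action is rotational;
- hyperplane stabilisers have weak finite height;
- both the *essential index condition* and the *Noetherian intersection of conjugates condition* (NICC) hold.

The third hypothesis is also necessary for a factor system. NICC says that for each hyperplane stabiliser $K$ and each sequence $(g_i)$, the groups $K\cap K^{g_1}\cap\dots\cap K^{g_n}$ are commensurable for all large $n$.

Shepherd [S] constructed a cocompact cube complex that satisfies NICC but has no factor system. He also constructed the group $\Lambda$ of Theorem C below. He left open whether $\Lambda$ is an HHG, whether it has some cubulation with a factor system, and whether a cocompact cube complex can contain a convex staircase. To my knowledge these questions, and Question A, have remained open.

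### New results

A *chain* is a sequence of hyperplanes $h_0,h_1,\dots$ bounding halfspaces $\mathfrak h_0\supsetneq\mathfrak h_1\supsetneq\cdots$. Consider the following condition.

> **(CC)** For every chain, the groups $\operatorname{Stab}(h_0)\cap\operatorname{Stab}(h_n)$ are commensurable with each other for all large $n$.

Call an HHS structure on $X$ *compatible* if its coarse median is at bounded distance from the cubical median. Structures coming from factor systems are compatible.

**Theorem A.** *The following are equivalent.*

1. *The action satisfies (CC).*
2. *$X$ has a compatible $G$-invariant HHS structure with finitely many orbits of domains. In particular, $G$ is an HHG.*
3. *$X$ has a compatible HHS structure, not assumed invariant.*

**Corollary B.** *NICC alone implies that $G$ is an HHG.*

*Proof.* Let $(h_i)$ be a chain. Apply NICC to each of the finitely many orbits of hyperplanes. It follows that the groups $\bigcap_{i\le n}\operatorname{Stab}(h_i)$ are eventually commensurable. The $n$th group has finite index in $\operatorname{Stab}(h_0)\cap\operatorname{Stab}(h_n)$, since finitely many hyperplanes separate $h_0$ from $h_n$. So (CC) holds. ∎

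This contains the hierarchical hyperbolicity conclusion of [HS] under all three hypotheses. It also covers complexes with no factor system, such as Shepherd's first example.

The next theorem shows that some hypothesis is needed even if arbitrary structures are allowed. Let $T_1,T_2$ be locally finite trees with all degrees at least $3$. Let $\Gamma\le\operatorname{Aut}T_1\times\operatorname{Aut}T_2$ act freely and cocompactly on $T_1\times T_2$. Suppose $a,b\in\Gamma$ form an *anti-torus*: they translate along a horizontal and a vertical line through a vertex $(p_1,p_2)$, and no nonzero powers of them commute. Such examples exist [W, JW]. Shepherd's group
$$\Lambda=\langle\Gamma,t\mid tat^{-1}=a\rangle$$
acts freely and cocompactly on a CAT(0) square complex.

**Theorem C.** *The group $\Lambda$ is not quasi-isometric to any HHS. In particular it is not an HHG, and none of its cocompact cubulations has a factor system.*

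**Theorem D.** *There is a finite nonpositively curved square complex whose universal cover contains, as a convex subcomplex, the staircase*
$$\Sigma=\bigcup_{1\le y<x}[x-1,x]\times[y-1,y]\qquad(x,y\in\mathbb Z).$$

Theorem D answers the staircase question of [HS] and disproves the visibility conjecture [BH, Conjecture 2.8].

The use of orthogonal complements and chains in §3 follows [HS], and the coned-off graphs in §4 are modelled on [BHS1, Ge]. Using quasiflats to control medians on products of trees, as in §6, is related to [FS]. Section 7 draws on the deterministic tilings of Kari–Papasoglu [KP] and on Lukkarila's idea of marking a diagonal with such tiles [L].

## 2. Background

### Cube complexes

We use vertices and the combinatorial metric. Write $I(x,y)$ for the interval and $m$ for the median. Let $H(x,y)$ be the set of hyperplanes separating $x$ from $y$, and $H(A)$ the set crossing $A$. For a set $\mathcal A$ of hyperplanes, $\mathcal A^\perp$ is the set of hyperplanes crossing every member of $\mathcal A$. A halfspace $\mathfrak h$ has complement $\mathfrak h^c$ and bounding hyperplane $h$.

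We use the following standard facts about convex subcomplexes $A,B$; see [HS, §§1–2].

**(C1)** The gate map satisfies $H(\mathfrak g_Ax,\mathfrak g_Ay)=H(x,y)\cap H(A)$. The subcomplex $\mathfrak g_A(B)$ is convex, with hyperplane set $H(A)\cap H(B)$. If subgroups of $G$ act cocompactly on $A$ and on $B$, their intersection acts cocompactly on $\mathfrak g_A(B)$.

**(C2)** A shortest geodesic from $A$ to $B$ crosses exactly the hyperplanes separating them. These lie in $(H(A)\cap H(B))^\perp$.

**(C3)** The parallel copies of $A$ form a convex subcomplex $A\times A^\perp$, and $H(A^\perp)=H(A)^\perp$.

Call $A$ *periodic* if its stabiliser acts cocompactly on it. Parallel copies of periodic subcomplexes are periodic. Let $\operatorname{Ess}(A)$ be the set of hyperplanes having points of $A$ arbitrarily deep on both sides. It depends only on the finite Hausdorff distance class of $A$.

A *core set* is a set $U=H(F)=\operatorname{Ess}(F)$, where $F$ is convex and periodic. We call such an $F$ a *model* of $U$. The empty set is a core set, modelled by any vertex.

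**(C4)** If $A$ is periodic, then $\operatorname{Ess}(A)$ is the largest core set contained in $H(A)$. It has a model inside $A$, at finite Hausdorff distance from $A$ [CS, Proposition 3.5].

Join two hyperplanes of a set when they do not cross. The resulting graph has at most $\dim X$ components, and we call the set *irreducible* if there is just one. The components of a core set are core sets, since they correspond to the product factors of a model.

**(C5)** Let $F$ model an irreducible core set, and let $\mathfrak a\subseteq\mathfrak b$ be bounded by hyperplanes of $F$. Then $g\mathfrak b\subsetneq\mathfrak a$ for some $g\in\operatorname{Stab}(F)$.

If $\operatorname{Stab}(F)$ fixes no point at infinity of $F$, this is the Double Skewering Lemma of [CS]. Otherwise $\operatorname{Stab}(F)$ is virtually cyclic, because it acts properly and contains a contracting isometry by rank rigidity [CS]. A suitable power of an infinite-order element then works.

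### Hierarchically hyperbolic spaces

We use [BHS2, Definition 1.1]. Each domain $U$ has a hyperbolic space $\mathcal CU$ and a projection $\pi_U$, which we may take to be coarsely onto. We write $d_U$ for distance after projection. Two domains are nested, orthogonal ($\perp$) or transverse ($\pitchfork$). A bounded set $\rho^V_U\subset\mathcal CU$ is defined when $V\sqsubsetneq U$ or $V\pitchfork U$. For a constant $E$, the following hold.

- *Consistency.* If $U\pitchfork V$, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}\le E$ for all $x$.
- *Bounded geodesic image (BGI).* If $V\sqsubsetneq U$ and $d_V(x,y)>E$, then geodesics from $\pi_Ux$ to $\pi_Uy$ pass within $E$ of $\rho^V_U$.
- *Partial realisation.* Given pairwise orthogonal $V_j$ and points $p_j$, some $z$ satisfies $d_{V_j}(z,p_j)\le E$, and $d_W(z,\rho^{V_j}_W)\le E$ whenever this is defined.
- *Uniqueness.* A bound on all the $d_U(x,y)$ bounds $d(x,y)$.
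- *Passing up* [BHS2, Lemma 2.5]. Given $M$, if sufficiently many distinct domains $V_i$ have $d_{V_i}(x,y)\ge E$, then some $V_i$ is properly nested in a domain $U$ with $d_U(x,y)\ge M$.

Any two points are joined by a *hierarchy path*, a uniform quasigeodesic whose projections are uniform unparametrised quasigeodesics. The coarse median $\mu(x,y,z)$ projects uniformly close to the centre of the corresponding triangle in every $\mathcal CU$. We take $\mu$ to be symmetric.

## 3. Essential orthogonal complements

For a set $\mathcal A$ of hyperplanes, let $\mathcal A^*$ be the union of all core sets contained in $\mathcal A^\perp$. The operation $*$ reverses inclusions. For a geodesic $\tau$, we abbreviate $H(\tau)^*$ to $\tau^*$ and $H(\tau)^\perp$ to $\tau^\perp$.

Suppose $\mathcal A$ is finite. Iterated gates of combinatorial hyperplanes give a convex subcomplex $Z(\mathcal A)$ with hyperplane set $\mathcal A^\perp$; put $Z(\emptyset)=X$. Let $K(\mathcal A)$ be the subgroup preserving each halfspace bounded by a member of $\mathcal A$. By (C1) it acts cocompactly on $Z(\mathcal A)$. Hence $\mathcal A^*=\operatorname{Ess}Z(\mathcal A)$.

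Call an arbitrary $\mathcal A$ *tame* if $\mathcal A^*=\mathcal A_0^*$ for some finite $\mathcal A_0\subseteq\mathcal A$. Equivalently, $\mathcal A_0^*\subseteq\mathcal A^\perp$. Finite unions of tame sets are tame. Projecting to $Z(\mathcal A_0)$ and using (C4) gives:

**(3.1)** *If $\mathcal A$ is tame, then $\mathcal A^*$ is a core set, and the number of hyperplanes of $\mathcal A^\perp\setminus\mathcal A^*$ crossed by a geodesic is bounded in terms of $\mathcal A$.*

**Lemma 1.** *(CC) holds if and only if every chain is tame.*

*Proof.* For a chain, put $\mathcal A_n=\{h_0,\dots,h_n\}$. Then $\mathcal A_n^\perp=\{h_0,h_n\}^\perp$, and $K(\mathcal A_n)$ has finite index in $\operatorname{Stab}(h_0)\cap\operatorname{Stab}(h_n)$. By properness, $K(\mathcal A_n)$ and $K(\mathcal A_{n'})$ are commensurable exactly when $Z(\mathcal A_n)$ and $Z(\mathcal A_{n'})$ are at finite Hausdorff distance. By (C4), this happens exactly when $\mathcal A_n^*=\mathcal A_{n'}^*$. ∎

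**Until the end of §4, assume (CC).** We also assume $X$ is unbounded, since otherwise Theorem A is trivial.

By Dilworth's theorem, the hyperplanes crossing a geodesic ray form finitely many finite or infinite chains. So they form a tame set.

**Lemma 2.** *Every ascending union of core sets is tame. In particular, every core set is tame.*

*Proof.* First let $U$ be an irreducible core set, and consider only halfspaces bounded by members of $U$. We claim:

$(\dagger)$ Every $\mathfrak h$ properly contains some $\mathfrak k$ with $\{h,k\}^*\subseteq U^\perp$.

Let $U[\mathfrak a]$ be the set of members of $U$ that bound a halfspace contained in $\mathfrak a$. We first show that every $\mathfrak h$ properly contains some $\mathfrak k$ with
$$\{h,k\}^*\subseteq U[\mathfrak k]^\perp.\tag{3.2}$$
If not, start with any $\mathfrak k_1\subsetneq\mathfrak h$, which exists by (C5). Successively choose $\mathfrak k_{n+1}\subsetneq\mathfrak k_n$ such that some member of $\{h,k_n\}^*$ does not cross $k_{n+1}$. The chain $h,k_1,k_2,\dots$ is not tame, a contradiction.

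Fix $\mathfrak h,\mathfrak k$ satisfying (3.2), and put $W=\{h,k\}^*$. Call $\mathfrak a$ *good* if $W\subseteq U[\mathfrak a]^\perp$. Then $\mathfrak k$ is good, and any halfspace inside a good one is good.

Suppose $\mathfrak a$ is good. By (3.2), choose $\mathfrak b\subsetneq\mathfrak a^c$ with $\{a,b\}^*\subseteq U[\mathfrak b]^\perp$. By (C5), some $g$ preserving $U$ satisfies $g\mathfrak a\subseteq g\mathfrak b^c\subseteq\mathfrak a$. Thus $ga,gb\in U[\mathfrak a]$, and so
$$W\subseteq\{ga,gb\}^*\subseteq U[g\mathfrak b]^\perp.$$
Since $\mathfrak a^c\subseteq g\mathfrak b$, the halfspace $\mathfrak a^c$ is good. Goodness therefore spreads from a hyperplane to every hyperplane disjoint from it. By irreducibility all halfspaces are good, which proves $(\dagger)$.

Now consider an ascending union of core sets. It has finitely many components, so it suffices to treat one. That component is an ascending union $\bigcup_{n\ge 0} U_n$ of irreducible core sets. Using $(\dagger)$, build a chain with $h_n\in U_n$ and $\{h_n,h_{n+1}\}^*\subseteq U_{n+1}^\perp$. This chain is tame. Hence, for some $r$ and all $n$,
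$$\{h_0,h_r\}^*\subseteq\{h_n,h_{n+1}\}^*\subseteq U_{n+1}^\perp.\qquad∎$$

If $U$ is a core set, it follows that $U^*$ is a core set. Also $U\subseteq U^{**}$, and hence $U^{***}=U^*$.

Call a core set *closed* if $U=U^{**}$. Thus $U^*$ is closed for every core set $U$, and $\mathcal A^{**}$ is closed for every tame $\mathcal A$. Both $\emptyset$ and $S=\operatorname{Ess}(X)$ are closed. If $\mathcal A\subseteq U$ and $U$ is closed, then $\mathcal A^{**}\subseteq U$.

For closed $U,V$, let $U\wedge V$ be the largest core set in $U\cap V$, which exists by (C1) and (C4). It is closed, because $(U\wedge V)^{**}$ is a core set in $U\cap V$.

In general $\mathcal A^{**}$ need not contain $\mathcal A$. However, a ray $\tau$ satisfies $H(\tau)\subseteq(\tau^*)^\perp$, so (3.1) applied to $\tau^*$ gives:

**(3.3)** *All but finitely many hyperplanes crossing a geodesic ray $\tau$ belong to $\tau^{**}$.*

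**Lemma 3.** *There is $R\ge1$ such that every geodesic $\tau$ of length $R$ crosses a member of $\tau^{**}$.*

*Proof.* Otherwise take counterexamples $\tau_n$ of length $n$. After translating and passing to a subsequence, they converge to a ray $\tau$. A long enough initial segment $\sigma$ has $\sigma^*=\tau^*$ and, by (3.3), crosses a member of $\sigma^{**}$. For large $n$ we have $\sigma\subseteq\tau_n$, so $\sigma^{**}\subseteq\tau_n^{**}$. This is a contradiction. ∎

**Lemma 4.** *There are finitely many orbits of closed sets, and strictly increasing sequences of closed sets have bounded length.*

*Proof.* If $W_1\subseteq W_2\subseteq\cdots$ are closed, then $W_n^*$ stabilises by Lemma 2. Hence so does $W_n=W_n^{**}$. In particular no closed set is properly contained in a translate of itself, so the second assertion follows from the first.

Call a closed set $W$ *bad* if some model of $W$ lies in models of closed sets from infinitely many orbits. If the first assertion fails, then $\emptyset$ is bad by cocompactness. By the previous paragraph there is then a maximal bad set $W$.

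Choose a model $F$ of $W$ and models $F_n\supseteq F$ of closed sets $U_n\ne W$ in distinct orbits. Since $\operatorname{Ess}(F_n)\neq\operatorname{Ess}(F)$, the complex $F_n$ lies in no finite neighbourhood of $F$. It therefore contains a geodesic $\tau_n$ of length $n$ that starts in $F$ and crosses no member of $W$. Translate by $\operatorname{Stab}(F)$ and pass to a subsequence, so that the $\tau_n$ converge to a ray $\tau$ starting at some $x\in F$.

Put $W'=(W\cup H(\tau))^{**}$. By (3.3), $W'\supsetneq W$. Since $H(\tau)$ is tame, replacing $\tau$ by a long initial segment does not change $W'$. Hence $W'\subseteq U_n$ for large $n$.

Fix a model $F'$ of $W'$. For large $n$, the subcomplex $\mathfrak g_{F_n}(F')\subseteq F_n$ is a parallel copy of $F'$ at distance at most $d(x,F')$ from $F'$. By (C3) and local finiteness there are finitely many such copies. So $W'$ is bad, contradicting maximality. ∎

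**Lemma 5.** *There is $R'\ge1$ with the following property. Let $U,V$ be closed, and let $\tau$ be a geodesic of length $R$. Then any geodesic crosses at most $R'$ members of each of the sets*
$$U^\perp\setminus U^*,\qquad \tau^\perp\setminus\tau^*,\qquad (U\cap V)\setminus(U\wedge V).$$

*Proof.* The first two bounds follow from (3.1), since there are finitely many orbits of $U$ and of $\tau$.

For the third, take a periodic convex $A$ with $H(A)=U\cap V$, and a model $F\subseteq A$ of $U\wedge V$. Suppose some point of $A$ is at distance at least $R$ from $F$. Then $A$ contains a geodesic $\sigma$ of length $R$ crossing no member of $U\wedge V$. But $\sigma^{**}$ is a core set in $U\cap V$, so it lies in $U\wedge V$. This contradicts Lemma 3. Thus $A\subseteq N_R(F)$, and projecting to $A$ gives the bound $2R$. ∎

## 4. Proof of (1) ⇒ (2)

### The structure

The domains are the nonempty closed sets. Nesting is inclusion, with maximal element $S$. Declare $U\perp V$ when $V\subseteq U^\perp$, or equivalently $V\subseteq U^*$.

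Let $\mathcal CU$ be the graph with vertex set $X^{(0)}$ in which distinct $x,y$ are adjacent if the set $H(x,y)\cap U$ either has at most one element or lies in a closed proper subset of $U$.

The projection $\pi_U$ is the identity on vertices, so it is onto and $1$-Lipschitz. For $V\subsetneq U$, the downward map $\rho^U_V:\mathcal CU\to\mathcal CV$ is also the identity on vertices.

Let $P_V$ be the union of the models of $V$. By (C3) it is a convex product with $H(P_V)=V\sqcup V^\perp$. When $V\subsetneq U$ or $V\pitchfork U$, put $\rho^V_U=\pi_U(P_V)$.

All of this is $G$-equivariant, and there are finitely many orbits of domains by Lemma 4. Put $C=4R'+1$.

**Lemma 6.** *Let $U$ be a domain and let $x,y$ be vertices. Each of the following implies $d_U(x,y)\le C$.*

*(a) Some closed $V$ with $U\not\subseteq V$ contains all but at most $R'$ members of $H(x,y)\cap U$.*

*(b) Some geodesic $\tau$ of length $R$ crosses no member of $U^\perp$ and satisfies $H(x,y)\cap U\subseteq\tau^\perp$.*

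*(c) $d(I(x,y),P_U)\ge R$.*

*Proof.* (a) By Lemma 5, at most $2R'$ members of $H(x,y)\cap U$ lie outside $U\wedge V\subsetneq U$. Cut a geodesic from $x$ to $y$ at the corresponding edges. Each of these edges, and each of the at most $2R'+1$ remaining subpaths, has endpoints at distance at most $1$ in $\mathcal CU$.

(b) Put $V=\tau^{***}$, a closed set containing $\tau^*$. By Lemma 3, some $h\in H(\tau)$ lies in $\tau^{**}$. It crosses every member of $V$ but not every member of $U$, so $U\not\subseteq V$. Now apply Lemma 5 and (a).

(c) By (C2), part (b) applies to an initial segment of a shortest geodesic from $I(x,y)$ to $P_U$. ∎

### The axioms

**Hyperbolicity and compatibility.** We use the following criterion [B2, Proposition 3.1]. Suppose each pair of vertices in a graph lies in a chosen connected subgraph. Suppose these subgraphs form uniformly thin triangles and have uniformly bounded diameter for pairs at distance at most $1$. Then the graph is uniformly hyperbolic, and the subgraphs are uniformly Hausdorff close to geodesics.

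Apply this to the subgraphs of $\mathcal CU$ spanned by the intervals $I(x,y)$. If $d_U(x,y)\le1$, then $I(x,y)$ has diameter at most $1$.

For thinness, let $p\in I(x,y)$ and $w=m(x,y,z)$. Put
$$p'=m(x,p,w)\in I(x,z),\qquad p''=m(y,p,w)\in I(y,z).$$
Members of $H(p,p')$ separate $\{p,y\}$ from $\{x,w\}$. Members of $H(p,p'')$ separate $\{p,x\}$ from $\{y,w\}$. So each of the former crosses each of the latter.

If $|H(p,p')\cap U|<R$, then $d_U(p,p')\le R$. Otherwise, projecting to a model of $U$ gives a geodesic $\tau$ of length $R$ with $H(\tau)\subseteq H(p,p')\cap U$. Lemma 6(b) then gives $d_U(p,p'')\le C$.

Thus the graphs $\mathcal CU$ are uniformly hyperbolic, and intervals are uniformly close to their geodesics. In particular, cubical medians project near the centres of triangles, which gives compatibility.

**Orthogonality and complexity.** Orthogonality is symmetric and passes to nested domains. Orthogonal domains are disjoint, hence incomparable. For $U\subseteq T$, every domain in $T$ orthogonal to $U$ lies in $T\wedge U^*\subsetneq T$, which is the required container. Finite complexity is Lemma 4.

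**The sets $\rho^V_U$.** If $\rho^V_U$ is defined, then $U\not\subseteq V$ and $U\not\subseteq V^*$. Two points of $P_V$ are joined by a geodesic crossing only members of $V$, followed by one crossing only members of $V^\perp$. Lemmas 5 and 6(a) give $\operatorname{diam}\rho^V_U\le2C$.

If $V\subseteq W$, then a model of $W$ contains a model of $V$. Hence $\rho^V_U$ meets $\rho^W_U$ whenever both are defined.

**Consistency.** The nested case is trivial, since $\rho^U_V\circ\pi_U=\pi_V$.

Let $U\pitchfork V$ and suppose $d_U(x,\rho^V_U)>C$. Let $y$ be the gate of $x$ in $P_V$. By Lemma 6(c), some $p\in I(x,y)$ is within $R$ of $P_U$. No member of $V$ separates $x$ from $p$. Hence $d_V(x,\rho^U_V)\le R+1$.

**Bounded geodesic image.** Let $V\subsetneq U$ and $d_V(x,y)>C$. By Lemma 6(c), $I(x,y)$ passes within $R$ of $P_V$. So every geodesic of $\mathcal CU$ from $x$ to $y$ passes within a uniform distance $c$ of $\rho^V_U$.

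**Large links.** Let $x=x_0,\dots,x_n=y$ be a geodesic in $\mathcal CU$. Choose closed sets $T_i\subsetneq U$, possibly empty, containing all but at most one member of $H(x_{i-1},x_i)\cap U$.

Suppose a domain $V\subsetneq U$ lies in no $T_i$. Lemma 6(a) gives $d_V(x_{i-1},x_i)\le C$ for all $i$. The $x_i$ within $c$ of $\rho^V_U$ lie in a subpath of length at most $2c+2C$. Applying BGI on either side of that subpath gives
$$d_V(x,y)\le E_0:=(2c+2C+4)C.$$

Keep only those $T_i$ that contain a domain $V$ with $d_V(x,y)>E_0$. There are at most $n$ of them, and every such $V\subsetneq U$ lies in one of them. For each one kept, $\rho^{T_i}_U$ meets the corresponding $\rho^V_U$. So BGI gives $d_U(x,\rho^{T_i}_U)\le n+c+2C$.

**Partial realisation.** Let the $V_j$ be pairwise orthogonal and let $p_j$ be vertices. The fibre
$$Q_j=\{z\in P_{V_j}:H(z,p_j)\cap V_j=\emptyset\}$$
is convex, and $H(Q_j)=V_j^\perp$.

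Suppose $h$ separates $Q_i$ from $Q_j$. Then $h\notin V_i^\perp\cup V_j^\perp$, a set which contains $V_i\cup V_j$. So $h$ separates $P_{V_i}$ from $P_{V_j}$. By (C2), $h\in V_i^\perp$, a contradiction.

By Helly's property the $Q_j$ have a common vertex $z$. It satisfies $d_{V_j}(z,p_j)\le1$ and lies in every $\rho^{V_j}_W$.

**Uniqueness.** Suppose $d_V(x,y)\le\kappa$ for all $V$, where $\kappa\ge1$. A geodesic in $\mathcal CU$ shows that $H(x,y)\cap U$ is covered by at most $\kappa$ sets, each a singleton or a closed proper subset of $U$. By induction, $|H(x,y)\cap S|\le\kappa^N$, where $N$ bounds the length of increasing sequences of domains. Lemma 5 with $U=\emptyset$ gives $d(x,y)\le\kappa^N+R'$.

This proves (1) ⇒ (2). The implication (2) ⇒ (3) is trivial.

## 5. Proof of (3) ⇒ (1)

Fix a compatible HHS structure. Geodesics of $X$ project uniformly close to geodesics, so convex subcomplexes have uniformly quasiconvex projections.

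Let $p,q$ be a closest pair of vertices in convex subcomplexes $A,A'$. Then $m(z,p,q)=p$ for $z\in A$, and $m(z',p,q)=q$ for $z'\in A'$. By compatibility and hyperbolicity there is a uniform $c$ with
$$d_U(A,A')\ge d_U(p,q)-c\quad\text{for all }U.\tag{5.1}$$
Fix $M$ much larger than $E$ and the hyperbolicity and quasiconvexity constants. Say that $U$ *separates* $A$ from $A'$ if $d_U(A,A')\ge M$. By uniqueness and (5.1), sufficiently distant convex subcomplexes are separated by some domain.

**Lemma 7.** *Suppose $U$ separates $A$ from $A'$ and $V$ separates $B$ from $B'$, all four being convex. If each of $A,A'$ meets each of $B,B'$, then $U\perp V$.*

*Proof.* Suppose $U\pitchfork V$. One of $A,A'$ projects far from $\rho^V_U$, and one of $B,B'$ projects far from $\rho^U_V$. A point in their intersection violates consistency.

Suppose $V\sqsubsetneq U$. One of $A,A'$ projects far from $\rho^V_U$. By quasiconvexity and BGI, its projection to $\mathcal CV$ has diameter at most $E$. But it meets both $B$ and $B'$. The case $U\sqsubsetneq V$ is symmetric.

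Suppose $U=V$. The four intersections give a geodesic quadrilateral in $\mathcal CU$ with both pairs of opposite sides far apart. This contradicts hyperbolicity. ∎

Fix a chain $\mathfrak h_0\supsetneq\mathfrak h_1\supsetneq\cdots$. Call $U$ *active at $n$* if it separates $\mathfrak h_n^c$ from $\mathfrak h_N$ for some $N$, and hence for all large $N$. A domain active at $n$ is active at all smaller indices.

**Lemma 8.** *Some domain is active at every $n$.*

*Proof.* Suppose not. The *level* of a domain is the maximal length of a strictly nested sequence of domains ending at it. We show by induction on $l$ that for each $n$, some domain of level at least $l$ is active at $n$. This contradicts finite complexity.

The case $l=1$ holds because $d(\mathfrak h_n^c,\mathfrak h_N)\to\infty$.

Assume the statement for $l$. Each domain is active at only finitely many indices. Applying the statement at larger and larger indices therefore gives infinitely many domains of level at least $l$ active at $n$. For large $N$, arbitrarily many of these separate $\mathfrak h_n^c$ from $\mathfrak h_N$. Apply passing up, with threshold $M+c$, to a closest pair of these two halfspaces. By (5.1), the resulting domain is active at $n$, and its level is at least $l+1$. ∎

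Let $U$ be given by Lemma 8, and choose $r$ such that $U$ separates $\mathfrak h_0^c$ from $\mathfrak h_r$. We show that every $k\in\{h_0,h_r\}^*$ crosses every $h_n$.

Let $\mathfrak k$ be either side of $k$. By (C5), it contains halfspaces $\mathfrak k'$ arbitrarily far from $\mathfrak k^c$ with $k'\in\{h_0,h_r\}^*$. Choose one that is separated from $\mathfrak k^c$ by a domain $V$. Both $k$ and $k'$ cross $h_0$ and $h_r$, so Lemma 7 gives $U\perp V$.

Given $n$, choose $N$ such that $U$ separates $\mathfrak h_n^c$ from $\mathfrak h_N$. Partial realisation gives $z$ with $d_U(z,\mathfrak h_N)\le E$ and $d_V(z,\mathfrak k')\le E$. Hence $z\in\mathfrak h_n\cap\mathfrak k$. Also $\mathfrak h_n^c\cap\mathfrak k\supseteq\mathfrak h_0^c\cap\mathfrak k\ne\emptyset$.

This holds for both sides of $k$, so $k$ crosses $h_n$. Thus every chain is tame, and Lemma 1 completes the proof of Theorem A. ∎

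## 6. Proof of Theorem C

Let $\ell\times\{p_2\}$ be the given axis of $a$. Attach an annulus, one square wide, to $\Gamma\backslash(T_1\times T_2)$, gluing both boundary circles along the loop representing $a$. The result is nonpositively curved and has fundamental group $\Lambda$ [S, §3].

Its universal cover $Y$ is a tree of convex copies of $T_1\times T_2$, which we call *pieces*. They are joined by strips attached along the translates of $\ell\times\{p_2\}$. Both boundary lines of a strip are horizontal in their pieces.

HHS structures transfer under quasi-isometries. So suppose, for a contradiction, that $Y$ has an HHS structure. We assume neither invariance nor compatibility.

### Two cited results

Attach a square-tiled plane to $Y$ at one vertex, and keep the name $Y$. This is again an HHS [BHS2, Theorem 9.3], and the plane supplies two orthogonal unbounded domains.

Asymptotic cones of a CAT(0) square complex contain no embedded $3$-cube [B1, Theorems 2.2 and 2.3]. Hence there is a constant such that no three pairwise orthogonal domains all have larger diameter. Otherwise products of hierarchy paths would give arbitrarily large, uniformly quasi-isometrically embedded $3$-cubes. In the terminology of [BHS3], $Y$ is asymphoric of rank $2$. Its coarse median therefore has rank $2$, and the following results apply.

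**(Q)** [BHS3, Theorem A and §4.] Every quasi-isometrically embedded plane in $Y$ is at finite Hausdorff distance from a finite union of standard orthants. Each orthant is hierarchically quasiconvex and projects metrically properly to $\mathcal CU\times\mathcal CV$ for some domains $U,V$. If $A,B$ are hierarchically quasiconvex, then for all large $r$ the set $N_r(A)\cap N_r(B)$ is at finite Hausdorff distance from a fixed hierarchically quasiconvex set.

**(B)** [B3, Proposition 4.8 and §6.] Give an asymptotic cone of $Y$ the median induced by $\mu$. After a bilipschitz change of metric, it is a complete median metric space of rank $2$. Let $\Delta$ be a product of two complete $\mathbb R$-trees in which every point has valence at least $3$. Then every bilipschitz embedding of $\Delta$ into such a space preserves medians.

We also use standard properties of a hierarchically quasiconvex set $A$ [BHS2, §§5, 7]. Any set at finite Hausdorff distance from $A$ is hierarchically quasiconvex. Hierarchy paths with endpoints near $A$ stay near $A$. The set $\mu(A,A,Y)$ lies in a finite neighbourhood of $A$.

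### Horizontal and vertical rays

Call a geodesic $\sigma$ *$D$-straight* if $\mu(x,y,z)$ lies within $D$ of the subsegment $\sigma[x,y]$, for all $x,y\in\sigma$ and $z\in Y$. If a geodesic is the concatenation of $D$-straight segments $[x,y]$ and $[y,z]$, then $\mu(x,y,z)$ is near both segments. Thus
$$d(\mu(x,y,z),y)\le3D.\tag{6.1}$$
In that case $\pi_Wy$ is uniformly close to $[\pi_Wx,\pi_Wz]$, for every domain $W$.

**Lemma 9.** *Every horizontal or vertical ray $\alpha$ in a piece is $D$-straight for some $D=D(\alpha)$. Moreover, $\pi_U(\alpha)$ is unbounded for some domain $U$.*

*Proof.* Say $\alpha$ is horizontal. Choose two lines of $T_1$ meeting exactly in the projection of $\alpha$, and two lines of $T_2$ with no common end. Pairing them gives two flats whose large neighbourhoods intersect at finite Hausdorff distance from $\alpha$.

By (Q), $\alpha$ is at finite Hausdorff distance from a finite union of hierarchically quasiconvex sets. One of these is unbounded. Being coarsely connected, it is at finite Hausdorff distance from $\alpha$. So $\alpha$ is hierarchically quasiconvex. An unbounded subset of $\alpha$ lies near a single orthant, which provides $U$.

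Let $x,y\in\alpha$ and $w=\mu(x,y,z)$. Then $w$ is near a point of $\alpha$. If that point is in $\alpha[x,y]$, we are done. Otherwise say it lies beyond $y$, as seen from $x$. A hierarchy path from $x$ to $w$ stays near $\alpha$, so it passes near $y$. Hence in every $\mathcal CW$, the point $y$ is near $[x,w]$ and $w$ is near $[x,y]$. By uniqueness, $d(w,y)$ is bounded in terms of $\alpha$. ∎

Call any $U$ with $\pi_U(\alpha)$ unbounded a *domain of $\alpha$*. This depends only on the finite Hausdorff distance class of $\alpha$. By (6.1), $\pi_U\alpha(n)$ then converges to a point of $\partial\mathcal CU$.

**Lemma 10.** *Let $\alpha$ be a horizontal ray and $\beta$ a vertical ray in the same piece. If $U$ is a domain of $\alpha$ and $V$ is a domain of $\beta$, then $U\perp V$.*

*Proof.* We may assume both rays start at $o$. Let $z_n$ be the fourth corner of the square spanned by $o,\alpha(n),\beta(n)$. Take the asymptotic cone with basepoint $o$, scaling factors $1/n$ and a nonprincipal ultrafilter $\omega$. All limits below are along $\omega$.

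Applying (B) to the cone of the piece gives $d(\mu(o,\alpha(n),z_n),\alpha(n))/n\to0$. By Lemma 9 these medians stay near $\alpha$, so they tend to infinity along $\alpha$. The same holds for $\beta$. In terms of Gromov products,
$$(\alpha(n)\mid z_n)_o\to\infty\ \text{ in }\mathcal CU,\qquad(\beta(n)\mid z_n)_o\to\infty\ \text{ in }\mathcal CV.$$

If $U\pitchfork V$, this contradicts consistency.

If $U=V$, it gives $(\alpha(n)\mid\beta(n))_o\to\infty$. But $\mu(\alpha(n),o,\beta(n))$ stays near $o$ by (6.1).

Suppose $U\sqsubsetneq V$. The points $\pi_Vz_n$ converge to a boundary point. So, on an $\omega$-large set of indices, the geodesics between them stay far from $\rho^U_V$. By BGI the points $\pi_Uz_n$ are bounded on that set, a contradiction. The case $V\sqsubsetneq U$ is symmetric. ∎

### Uniformity on a subtree

Fix a piece $P=T_1\times T_2$, a fibre $T_1\times\{q\}$, and a vertex $o$ of that fibre. For each $D$, the ends $\xi$ for which $[o,\xi)$ is $D$-straight form a closed subset of $\partial T_1$. By Lemma 9 these sets cover $\partial T_1$. Baire's theorem gives a constant $D$ and a half-tree $T'$ of the fibre, not containing $o$, such that all rays from $o$ into $T'$ are $D$-straight.

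Split any segment of $T'$ at its point nearest $o$, and apply (6.1) both there and within the two halves. We obtain $D'$ such that, for every $W$,
$$y\in[x,z]\subseteq T'\ \Longrightarrow\ d_W\big(y,[\pi_Wx,\pi_Wz]\big)\le D'.\tag{6.2}$$

The stabiliser of $q$ in $\Gamma$ acts freely and cocompactly on $T_1$. So some element of it moves $\ell\times\{q\}$ into $T'$. Conjugating $a$ and $b$, we may assume $\ell\times\{q\}\subseteq T'$.

Choose a ray $\alpha\subseteq\ell\times\{q\}$, with initial vertex $u$ and end $\xi$, and a domain $U$ of $\alpha$. Choose $v\in\alpha$ with $d_U(u,v)$ much larger than $D'$ and the HHS constants.

No power $b^k$ with $k>0$ fixes $\xi$. Otherwise $b^k$ would fix the ray $[p_1,\xi)$. Inverting $a$ if necessary, the elements $a^{-n}b^ka^n$ with $n\ge0$ would then all fix $p_1$ and move $p_2$ the same distance. By properness two of them would coincide, contradicting the anti-torus property.

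On the other hand, $b$ fixes $p_1$, so suitable powers $b^k$ fix arbitrarily large balls of $T_1$ pointwise. We can therefore choose $k>0$ such that the line
$$\lambda=b^k\ell\times\{q\}$$
lies in $T'$, contains $u$ and $v$, and does not have $\xi$ as an end.

The parallel line $L=b^k(\ell\times\{p_2\})$ bounds a strip leading to another piece $P'$. Let $\beta$ be a vertical ray in $P'$, and let $V$ be a domain of $\beta$.

**Lemma 11.** $U\perp V$.

*Proof.* Let $\lambda^-$ and $\lambda^+$ be the rays of $\lambda$ before $u$ and beyond $v$. Choose domains $U^\pm$ of $\lambda^\pm$. These rays are parallel to horizontal rays of $P'$, so $U^\pm\perp V$ by Lemma 10.

By the same lemma, a domain of a vertical ray of $P$ is orthogonal to $U$, $U^+$ and $U^-$. There are no three pairwise orthogonal unbounded domains, so $U\not\perp U^\pm$.

Suppose $U\not\perp V$. Then $U\not\sqsubseteq U^\pm$, since $U^\pm\perp V$. Also $U\not\sqsubseteq V$, since $U\not\perp U^+$. So $\rho^{U^\pm}_U$ and $\rho^V_U$ are defined. Partial realisation for the pairs $\{U^\pm,V\}$ shows that both sets $\rho^{U^\pm}_U$ are uniformly close to $\rho^V_U$, and hence to each other.

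However, $\rho^{U^\pm}_U$ is uniformly close to $\pi_U(\lambda^\pm)$, because $\lambda^\pm$ has unbounded projection to $\mathcal CU^\pm$. This follows from consistency if $U^\pm\pitchfork U$, and from BGI and (6.2) if $U^\pm\sqsubsetneq U$. By (6.2), $d_U(\lambda^-,\lambda^+)\ge d_U(u,v)-4D'$. This contradicts the choice of $v$. ∎

### The contradiction

The set $\pi_V(L)$ is bounded. Otherwise $V$ would be a domain of a horizontal ray of $P'$, and Lemma 10 would give $V\perp V$. Hence $d_V(\beta(n),L)\to\infty$.

The ray $\alpha$ and the two rays of $\lambda$ from $u$ are straight, and $\xi$ is not an end of $\lambda$. So the medians $\mu(u,\alpha(n),y)$, for $y\in\lambda$ and $n\geq 0$, form a bounded set. Hence $d_U(\alpha(n),\lambda)\to\infty$, and so $d_U(\alpha(n),L)\to\infty$.

By Lemma 11 and partial realisation, there are points $w_n$ with
$$d_U(w_n,\alpha(n))\le E,\qquad d_V(w_n,\beta(n))\le E.$$
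Join $\alpha(n)$ to $w_n$, and $w_n$ to $\beta(n)$, by hierarchy paths. On the first path, $\pi_U$ stays uniformly near $\pi_U\alpha(n)$. On the second, $\pi_V$ stays uniformly near $\pi_V\beta(n)$. The distance from both paths to $L$ therefore tends to infinity.

Their concatenation has uniformly bounded steps and runs from $P$ to $P'$. This is impossible, because the strip along $L$ separates $P$ from $P'$. Theorem C follows. ∎

## 7. Proof of Theorem D

Orient the edges of $\Sigma$ rightwards and upwards. We construct an edge-colouring with finitely many colours, using different colours for horizontal and vertical edges, such that:

**(i)** for each of the four corners, the colours of the two sides at that corner determine all four colours of a square;

**(ii)** the bottom and right sides of a missing square $[x-1,x]^2$, with $x\ge2$, carry a pair of colours that is not the bottom-right pair of any square of $\Sigma$.

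This suffices. Let $K$ have one vertex, one oriented loop for each colour, and one square for each coloured square occurring in $\Sigma$. By (i), its link is a bipartite graph without multiple edges, so $K$ is nonpositively curved. The natural map $\Sigma\to K$ is injective on links. The image of a link could fail to be full only at a concave corner of $\Sigma$, and (ii) excludes this. So the map is a local isometry, and it lifts to a convex embedding $\Sigma\to\widetilde K$.

### Detecting valuations

Let $\nu$ be the $2$-adic valuation. For $x,y\ge0$, let $f(x,y)\in\mathbb Z/3$ be the residue of the bitwise AND of $x$ and $y$. For $x,y\ge1$, comparing binary expansions gives the following identities.

- If $\nu(x)<\nu(y)$, then $f(x,y)=f(x-1,y)$ and $f(x,y-1)=f(x-1,y-1)+1$. The case $\nu(x)>\nu(y)$ is symmetric.
- If $\nu(x)=\nu(y)=k$, then $f(x,y)=f(x-1,y-1)+1$ and $f(x-1,y)=f(x,y-1)=f(x,y)-2^k$.

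In every case the four residues
$$f(x,y),\quad f(x-1,y),\quad f(x,y-1),\quad f(x-1,y-1)+1$$
split into two equal pairs. So any three determine the fourth. Moreover, $\nu(x)=\nu(y)$ exactly when $f(x,y)$ differs from both $f(x-1,y)$ and $f(x,y-1)$.

The square $[x-1,x]\times[y-1,y]$ lies in *column* $x$ and *row* $y$. Its horizontal sides belong to that column, and its vertical sides belong to that row. We call rows and columns *bands*.

The first part of the colour of an edge records:

- whether it is horizontal or vertical;
- the parity of the index of its band;
- the ordered lists of values of $f$ at the lattice points on its images under $(x,y)\mapsto(x,2y)$ and $(x,y)\mapsto(2x,y)$.

Each image of a square is a union of two unit squares. Applying the three-determine-the-fourth rule twice shows that this part of the colouring satisfies (i). It also determines whether $\nu(x)=\nu(y)+1$ and whether $\nu(y)=\nu(x)+1$.

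Call the square a *junction* if $|\nu(x)-\nu(y)|=1$. At a junction, the band whose index has smaller valuation is *minor* and the other is *major*. Thus two adjacent colours determine whether a square is a junction, which band is minor, and the parities of both indices.

### Counters

Number the edges belonging to each band by *depth* $0,1,2,\dots$, starting at the stepped boundary of $\Sigma$. Put $d=x-y$. In both of its bands, the square in column $x$ and row $y$ lies between an *entry* edge of depth $d-1$ and an *exit* edge of depth $d$. The exit edges are its bottom and right sides.

Consider a band of index $n$, and put $k=\nu(n)$. Exactly one $\delta\in\{5\cdot2^k,7\cdot2^k\}$ satisfies $\nu(n\pm\delta)=k+1$, where the sign is $+$ for rows and $-$ for columns. Give the edge of depth $e$ in this band the *counter*
$$c(e)=\begin{cases}\lfloor e/2^k+1/2\rfloor,&e<\delta,\\ \infty,&e\ge\delta.\end{cases}$$
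Counters lie in $\{0,\dots,7,\infty\}$. They form the second part of the colour.

**Proof of (i).** Two adjacent sides supply one counter from each band.

First consider a band that is not minor at the given square. Then $d\ne\delta$, so its entry and exit counters are both finite or both infinite. If they are finite, the counter increases by $1$ when the index is odd or the band is major, and is otherwise unchanged. Indeed, for even $n$ the floor increases exactly when $\nu(d)=\nu(n)-1$, which means the band is major. So either counter of this band determines the other.

It remains to treat the minor band at a junction. Let $k$ be the valuation of its index. Then $d=j2^k$ with $j$ odd. We already know the exit counter of the major band. If it is finite, it equals $(j+1)/2$ and determines $j$. If it is infinite, then $d\ge5\cdot2^{k+1}$, so $j\ge10$.

Put $j'=j-1$ if $k=0$, and $j'=j$ otherwise. The known parities distinguish these two cases. The counters of the minor band are as follows.

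| $j$ | entry | exit |
|---|---|---|
| $1,3$ | $j'$ | $j$ |
| $5,7$ | $j'$ | $\infty$ |
| $\ge9$ | $\infty$ | $\infty$ |

They are determined in every case, which proves (i).

**Proof of (ii).** The bottom and right sides of a missing square have depth $0$, so both counters are $0$. In a square of $\Sigma$, the number $d$ is a positive multiple of $2^{\min(\nu(x),\nu(y))}$. So at least one exit counter is nonzero. This proves (ii), and Theorem D. ∎

The hyperplanes running along the rows of $\Sigma$ represent a simplex of the simplicial boundary of $\widetilde K$. Suppose a geodesic ray crossed exactly these hyperplanes, up to finitely many. Its gate projection to $\Sigma$ would cross infinitely many rows but only finitely many columns, which is impossible. So this simplex is invisible, contrary to [BH, Conjecture 2.8].
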